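\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\title[Polynomial bounds of singular sets]{Polynomial bounds of singular sets for elliptic equations with square Dini coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

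\begin{abstract}
Let $u$ solve $\dv(a\nabla u)+b\cdot\nabla u+Vu=0$ and have doubling index at most $\cD$. We prove that the $r$-neighborhood of its singular set has volume at most $C(1+\cD)^C\rho^{-2}r^2$, where $\rho$ is a scale below which the equation is polynomially close to one with constant coefficients. For H\"older leading coefficients, and so for Lipschitz or smooth ones, the bound is polynomial in $\cD$. The earlier bounds for nonanalytic coefficients were of order $\exp(C\cD^2)$. The modulus of continuity of $a$ is only required to be square Dini, and we show that this condition is sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the singular set of a solution to a second-order elliptic equation. The main result is a codimension-two volume estimate with polynomial dependence on the doubling index, under a sharp continuity assumption on the leading coefficients.

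Let $n\ge2$ and $p>n/2$, and let $u\in W^{1,2}(B_2)$ be a nontrivial real weak solution of
\begin{equation}\label{eq}
\dv(a\nabla u)+b\cdot\nabla u+Vu=0\qquad\text{in }B_2\subset\R^n .
\end{equation}
We assume that $a$ is symmetric and that, for a nondecreasing function $\omega$,
\begin{equation}\label{coef}
\lambda I\le a\le\lambda^{-1}I,\qquad |a(x)-a(y)|\le\omega(|x-y|),\qquad \int_0^1\frac{\omega(t)^2}{t}\,dt<\infty .
\end{equation}
The lower-order terms and the solution satisfy
\begin{gather}
\bigl\||b|^2+|V|\bigr\|_{L^p(B_2)}\le M,\label{pot}\\
\int_{B_{2r}(x)}u^2\le 2^n4^{\cD}\int_{B_r(x)}u^2\qquad\text{whenever }B_{2r}(x)\subset B_2 .\label{doub}
\end{gather}
Such a solution need not be $C^1$. By Proposition \ref{mono} below, however, the vanishing order
\[
d(x)=\lim_{r\to0}\frac{\log\bigl(r^{-n}\int_{B_r(x)}u^2\bigr)}{2\log r}
\]
exists and is an integer. We set $S(u)=\{x\in B_1:d(x)\ge2\}$. If $\omega$ is Dini and $p>n$, the same proposition shows that this is the usual set $\{u=0,\ \nabla u=0\}$.

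Lin \cite{Lin} conjectured that, for Lipschitz $a$, the measure $\mathcal H^{n-2}(S(u))$ is at most quadratic in the frequency. Finiteness for smooth coefficients is due to Han, Hardt and Lin \cite{HHL}. Following \cite{CNV}, Naber and Valtorta \cite{NV} proved a Minkowski estimate with constant $\exp(C\cD^2)$ for Lipschitz coefficients, and Huang and Jiang \cite{HJ} extended it to H\"older coefficients under \eqref{doub}. Dini coefficients were treated by Wang and Zhu \cite{WZ} and, for critical sets, by Jiang and Wang \cite{JW}. The bound in \cite{WZ}, for $b=0$ and $p>n$, is $C(1+M)^Ce^{C(1+\cD)^2}\rho^{-2}r^2$. There $\rho$ must be so small that $\int_0^\rho\omega(t)\,dt/t$ is at most $c(1+M)^{-C}e^{-C(1+\cD)^2}$.

Much more is known for harmonic functions. A quasipolynomial bound of Foster and an unpublished polynomial bound of Foster, Greilhuber, Malinnikova and Nazarov are reported in \cite{SZ,FGJW}. Shen and Zhuge \cite{SZ} bounded the Hausdorff measure of the critical set by $C\cD^2\log^2(2+\cD)$. Foster, Greilhuber, Jiang and Wang \cite{FGJW} then proved the sharp bound $C\cD^2$, also for analytic metrics. These two proofs rely on analyticity. To our knowledge $\exp(C\cD^2)$ has remained the best bound in dimensions $n\ge3$ even for $C^\infty$ coefficients.

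\begin{theorem}\label{main}
Assume \eqref{eq}--\eqref{doub}. There are $c,C>0$, depending only on $n,p,\lambda$, with the following property. If $0<\rho\le1$ and
\begin{equation}\label{rho}
\int_0^\rho\frac{\omega(t)^2}{t}\,dt+M\rho^{2-n/p}\le c(1+\cD)^{-C},
\end{equation}
then for every $0<r\le1$,
\[
\bigl|\{z\in B_1:\dist(z,S(u))<r\}\bigr|\le C(1+\cD)^C\rho^{-2}r^2 .
\]
\end{theorem}

This contains \cite[Theorem 1]{WZ}. Solving \eqref{rho} for a H\"older modulus gives the next statement.

\begin{corollary}\label{holder}
If $\omega(t)\le C't^\alpha$ with $0<\alpha\le1$, then
\[
\bigl|\{z\in B_1:\dist(z,S(u))<r\}\bigr|\le C(1+M)^{\frac{2p}{2p-n}}(1+\cD)^Cr^2 ,
\]
where $C=C(n,p,\lambda,\alpha,C')$.
\end{corollary}

For Lipschitz $a$ and bounded $b,V$, a frequency bound $N$ gives \eqref{doub} on a smaller ball with $\cD\le C(1+N)$ \cite{GL}. Hence Lin's conjecture holds with the exponent $2$ replaced by a larger one. With the doubling estimate of \cite{DF}, it also follows that the singular set of a Laplace eigenfunction on a closed smooth manifold has $\mathcal H^{n-2}$-measure bounded by a power of the eigenvalue.

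The integral condition in \eqref{coef} cannot be relaxed.

\begin{theorem}\label{sharp}
Let $n\ge3$. Let $\omega$ be bounded and nondecreasing, with $\omega(t)\le C\omega(t^2)$ on $(0,1]$ and $\int_0^1\omega(t)^2\,dt/t=\infty$; for example, $\omega(t)=(\log(e/t))^{-1/2}$ for $t\le1$. There are a symmetric uniformly elliptic $a$ with modulus $\omega$ and a solution of $\dv(a\nabla u)=0$ in $B_2$ that satisfies \eqref{doub} and has $\mathcal H^{n-2}(S(u))=\infty$.
\end{theorem}

\begin{remark}
We do not find the best power of $\cD$, and we do not treat critical points outside the nodal set. The power $2$ should not be expected in this generality. The preprint \cite{OAI} constructs a smooth metric on $S^4\times S^1$ and eigenfunctions $\varphi$, with eigenvalues $\mu^2\to\infty$, whose nodal volume exceeds $\mu^{1+\epsilon}$ for a fixed $\epsilon>0$. The functions $\varphi(x)\sin(\mu y)e^{\sqrt2\mu z}$ are harmonic for the product metric. They have $\cD\le C\mu$ by \cite{DF}, and their singular sets have measure at least $c\mu^{2+\epsilon}$ in some fixed chart. Granting \cite{OAI}, the power in Corollary \ref{holder} must exceed $2$ when $n\ge7$, even for smooth coefficients. Nothing below depends on this remark.
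\end{remark}

We turn to the boundary problem. Let $\Omega$ be a bounded connected $C^{1,\alpha}$ domain, let $p>n$ and $M=\|V\|_{L^p(\Omega)}$, and let $u\in W_0^{1,2}(\Omega)$ be a nontrivial solution of $\Delta u+Vu=0$. Write $S_\Omega(u)=\{x\in\Omega:u=|\nabla u|=0\}$. For such domains, the estimate of \cite[Theorem 2]{WZ} grows like $\exp(CM^{4p/(3p-2n)})$.

\begin{corollary}\label{bdry}
There are $r_1,C$, depending only on $n,p,\Omega$, such that for $x_0\in\partial\Omega$ and $0<r\le r_1$,
\[
\bigl|\{x\in\Omega\cap B_{r_1}(x_0):\dist(x,S_\Omega(u)\cap B_{2r_1}(x_0))<r\}\bigr|\le C(1+M)^Cr^2 .
\]
\end{corollary}

As in \cite{NV,HJ,WZ}, the proof relates the geometry of $S(u)$ to the drop of a frequency. Those papers pay a factor each time the frequency falls by one. We pay a factor only when it falls by a fixed proportion, as Logunov \cite{Log} does for nodal sets. Three ingredients make this possible.

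First, a Gaussian frequency, in the spirit of \cite{Poon}, is monotone up to an error that is quadratic in $\omega$ and polynomial in $\cD$. (Projections onto harmonic polynomials are also used in \cite{JW}.) Second, the squared flatness of a set of points with frequency near $N_0$ is controlled by the relative drop of frequency, with constants independent of $N_0$. Third, a singular point that leaves a very flat set of this kind loses most of its frequency. An extremal argument combines these facts. It uses a heat-flow inequality in the role that the discrete Reifenberg theorem plays in \cite{NV2}. The computation behind that inequality is of the kind used for entropy powers \cite{ST}.

Throughout, $k=n-2$, and $\pi_L$ is the orthogonal projection onto a subspace $L$. A constant is structural if it depends only on $n,p,\lambda$. The letters $c,C$ denote structural constants unless we say otherwise.

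\section{Almost monotone formula}\label{s2}

Fix $x_0\in B_1$. After an affine change of variables with structural distortion, $x_0=0$, $a(0)=I$, and \eqref{eq} holds in $B_2$. This replaces $\omega(t)$ by $C\omega(Ct)$ and $M$ by $CM$. Iterating \eqref{doub} gives, with $\Lambda=C(1+\cD)\ge8$,
\begin{equation}\label{growth}
\int_{B_{Rr}(x)}u^2\le(2R)^\Lambda\int_{B_r(x)}u^2\qquad(R\ge1,\ B_{Rr}(x)\subset B_2).
\end{equation}
We take $\omega$ to be the exact modulus of $a$, so that $\omega(Rt)\le(R+1)\omega(t)$. We multiply $u$ by a cutoff equal to one on $B_1$ and supported in $B_{3/2}$, and still write $u$ for the product. Put
\[
\eta_0(t)=\omega(\sqrt t)+\bigl(Mt^{1-n/2p}\bigr)^{1/2}+\sqrt t,\qquad \eta=\Lambda^{q_0}\eta_0,\qquad\kappa=c_0/\Lambda .
\]
Here $q_0\ge2$ is a large and $c_0$ a small structural constant. If the constants in \eqref{rho} are suitably chosen, then $t_*=c\rho^2\Lambda^{-2q_0-2}$ satisfies
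\begin{equation}\label{small}
\eta(t_*)^2+\int_0^{t_*}\eta(t)^2\,\frac{dt}t\le\kappa^2 .
\end{equation}
Let $B_*=B_{\sqrt{t_*}}$, $S_*=S(u)\cap B_*$ and $A_x=a(x)^{1/2}$. Then $|A_x-I|\le C\kappa\Lambda^{-2}$ on $B_*$.

\subsection{Interior estimates and rescaling}
Let $\gamma_t$ be the centered Gaussian density with covariance $tI$, and let $\gamma=\gamma_1$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\gamma)$, and $[y]=(1+|y|^2)^{1/2}$. For all $x$ and $t>0$ put
\[
f(x,t)=\log\int u(y)^2\gamma_t(y-x)\,dy .
\]
For $x\in B_*$ and $0<t\le t_*$ put $U(y)=u(x+\sqrt tA_xy)$ and $u_{x,t}=U/\|U\|$. We write $\langle\Delta U,\varphi\rangle$ for $-\int\nabla U\cdot\nabla(\varphi\gamma)\,dy$.

\begin{lemma}\label{int}
If $q_0$ is large, then for $0\le j\le6$,
\begin{gather}
\|[y]^jU\|+\Lambda^{-1/2}\|[y]^j\nabla U\|\le C\Lambda^{j/2}\|U\|,\qquad |f(x,t)-\log\|U\|^2|\le C\kappa,\label{mom}\\
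|\langle\Delta U,\varphi\rangle|\le\Lambda^{-2}\eta(t)\,\|U\|\,\bigl\|[y]^{-3}(|\varphi|+|\nabla\varphi|)\bigr\|.\label{src}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{growth}, the shell $|y|\sim R\sqrt\Lambda$, $R\ge1$, contributes at most $(CR)^\Lambda e^{-cR^2\Lambda}\|U\|^2$ to $\|U\|^2$. This gives the moment bounds for $U$. They hold equally when $A_x$ is replaced by any matrix on the segment from $I$ to $A_x$. Differentiating the Gaussian density along that segment gives $|f-\log\|U\|^2|\le C\Lambda|A_x-I|$. The gradient bounds follow from Caccioppoli's inequality on balls of radius $1/[y]$, on which $\gamma$ is comparable to a constant.

Since $t\le c\Lambda^{-2}$, the same estimates show that the region where the cutoff acts contributes only a relative error $e^{-c/t}$. The term $\sqrt t$ in $\eta_0$ absorbs it. Elsewhere $U$ solves an equation of the form \eqref{eq} with
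\[
|\tilde a(y)-I|\le C\eta_0[y],\qquad\|\tilde b\|_{L^{2p}}+\|\tilde V\|_{L^p}\le C\eta_0 .
\]
Test it with $\varphi\gamma$. Estimate the term with $\tilde a-I$ by Cauchy--Schwarz. Estimate the lower-order terms by H\"older's inequality and the embedding $W^{1,2}(\R^n)\subset L^{2p/(p-1)}$, applied to $[y]^4U\sqrt\gamma$ and $[y]^{-4}\varphi\sqrt\gamma$. By \eqref{mom} the result is \eqref{src} with the factor $\Lambda^C\eta_0$.
\end{proof}

\subsection{Harmonic approximation}
Let $\cN=y\cdot\nabla-\Delta$. Its eigenspace $\mathcal H_j$ with eigenvalue $j$ consists of the Hermite polynomials of degree $j$. The harmonic elements of $\mathcal H_j$ are exactly the homogeneous harmonic polynomials of degree $j$. Let $\Pi$ be the orthogonal projection onto the closed span of the harmonic polynomials. Write $h=\Pi U=\sum_jP_j$ with $P_j\in\mathcal H_j$, and define
\[
\bar N(x,t)=\frac{\langle\cN h,h\rangle}{\|h\|^2},\qquad W(x,t)=\frac{\|(\cN-\bar N)h\|^2}{\|h\|^2}.
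\]

\begin{lemma}\label{harm}
We have $\|U-h\|+\|\Pi\Delta U\|\le C\Lambda^{-2}\eta\|U\|$ and $\|\cN h\|\le C\Lambda\|U\|$. If $d$ is an integer nearest to $\bar N$, then $|\bar N-d|\le2W$ and
\begin{equation}\label{res}
\|U-P_d\|^2+\bigl\|e^{-|y|^2/8\Lambda}(y\cdot\nabla U-dU)\bigr\|^2\le C(W+\eta^2)\|U\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The adjoint of $\Delta$ is $\Delta^*=\sum_i(y_i-\partial_i)^2$, and $\Delta\Delta^*=\Delta^*\Delta+4\cN+2n$. Hence
\begin{equation}\label{gap}
(4j+2n)\|v-\Pi v\|^2\le\|\Delta v\|^2\qquad(v\in\mathcal H_{j+2}).
\end{equation}
Since $\|\nabla\varphi\|^2=\langle\cN\varphi,\varphi\rangle$, inequality \eqref{src} bounds $\|(1+\cN)^{-1/2}\Delta U\|$. So \eqref{gap} bounds $\|U-h\|$.

For a harmonic polynomial $\varphi$ we have $\int|\nabla\varphi|^2[y]^{-2}\gamma=\frac12\int\varphi^2\Delta([y]^{-2}\gamma)\le C\|\varphi\|^2$. So \eqref{src} also bounds $\|\Pi\Delta U\|$. The identity
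\begin{equation}\label{Nh}
\cN h=\Pi(y\cdot\nabla U)-\Pi\Delta U
\end{equation}
and \eqref{mom} now bound $\|\cN h\|$.

The numbers $\bar N$ and $W$ are the mean and variance of an integer-valued random variable. Hence $W\ge|\bar N-d|/2$ and $\|(\cN-d)h\|^2\le2W\|h\|^2$. Since $\cN h=y\cdot\nabla h$, it remains to estimate the gradient of $E=U-h$. Use \eqref{src} with $\varphi=\Psi E$, where $\Psi=[y]^2e^{-|y|^2/4\Lambda}$. We have
\[
-\langle\Delta U,\Psi E\rangle=\|\Psi^{1/2}\nabla E\|^2-\tfrac12\int E^2\Delta(\Psi\gamma),\qquad|\Delta(\Psi\gamma)|\le C\Lambda^2\gamma .
\]
Thus $\|\Psi^{1/2}\nabla E\|\le C\eta\|U\|$. As $d\le C\Lambda$, \eqref{res} follows.
\end{proof}

\subsection{Almost monotonicity}

\begin{proposition}\label{mono}
For a structural $C_1$, the frequency $N(x,t)=\bar N(x,t)+C_1\int_0^t\eta(s)^2\,ds/s$ satisfies $N\le C_0\Lambda$ and
\begin{gather}
t\,\partial_tN\ge\tfrac12W+\eta^2,\label{dN}\\
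f(x,t')-f(x,t)=\int_t^{t'}N(x,s)\,\frac{ds}s+O\Bigl(\kappa\Bigl(1+\log\frac{t'}t\Bigr)\Bigr)\qquad(t\le t'\le t_*).\label{df}
\end{gather}
The limit $N(x,0+)$ is an integer and equals $d(x)$. In particular $N\ge2$ on $S_*$. If $\omega$ is Dini and $p>n$, then $d(x)\ge2$ exactly when $u(x)=|\nabla u(x)|=0$.
\end{proposition}

\begin{proof}
We have $2t\partial_tU=y\cdot\nabla U$. By \eqref{Nh}, $2t\partial_th=\cN h+\Pi\Delta U$. Therefore
\begin{equation}\label{ode}
t\partial_t\log\|h\|^2=\bar N+O(\eta),\qquad t\partial_t\frac h{\|h\|}=\frac{(\cN-\bar N)h}{2\|h\|}+O(\eta),
\end{equation}
and
\[
t\partial_t\bar N=\frac{\langle(\cN-\bar N)h,\ \cN h+\Pi\Delta U\rangle}{\|h\|^2}\ge W-C\eta\sqrt W\ge\tfrac12W-C\eta^2 .
\]
This proves \eqref{dN}. Formula \eqref{df} follows from \eqref{ode}, \eqref{mom} and \eqref{small}.

By \eqref{dN}, $\int_0W\,dt/t<\infty$. Since $\dist(\bar N,\mathbb Z)\le2W$, the limit $d=N(x,0+)$ is an integer and $\int_0|\bar N-d|\,dt/t<\infty$. By \eqref{growth}, $\|h\|^2$ is comparable to $t^{-n/2}\int_{B_{\sqrt t}(x)}u^2$, with constants depending on $\Lambda$. So \eqref{ode} gives $d=d(x)$.

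If $\omega$ is Dini and $p>n$, then $u\in C^1$ and $\int_0\eta\,dt/t<\infty$. By \eqref{ode}, $t^{-d}\|h\|^2$ then has a positive finite limit. This gives the last assertion.
\end{proof}

From now on we work at a level $N_0\in[2,C_0\Lambda]$ and use radii in place of variances. Put
\[
t(r)=\frac{r^2}{2N_0},\qquad F(x,r)=f(x,t(r)),\qquad\fn(x,r)=\frac{N(x,t(r))}{N_0}.
\]
Let $\PP_{x,r}$ be the probability measure proportional to $u(x+y)^2\gamma_{t(r)}(y)\,dy$. Then
\begin{equation}\label{Phi}
F(x+h,r)-F(x,r)=\Phi_{x,r}(h)-\frac{N_0|h|^2}{r^2},\qquad\Phi_{x,r}(h)=\log\int e^{2N_0h\cdot y/r^2}\,d\PP_{x,r}(y).
\end{equation}
The function $\Phi_{x,r}$ is convex.

We say that $x\in B_*$ is \emph{$\delta$-pinched on $[r_1,r_2]$} if $t(r_2)\le t_*$, if $\frac12\le\fn(x,\cdot)\le1$ on this interval, and if $\fn(x,r_2)-\fn(x,r_1)\le\delta$. By \eqref{df} there is then $\nu\in[N_0/2,N_0]$ such that, on the interval,
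\begin{equation}\label{aff}
|F(x,r')-F(x,r)-2\nu\log(r'/r)|\le C(\delta N_0+\kappa)\bigl(1+|\log(r'/r)|\bigr).
\end{equation}

For $t<t'$ we have the pointwise inequality
\begin{equation}\label{ker}
\gamma_t(y-x')\le(t'/t)^{n/2}e^{|x-x'|^2/2(t'-t)}\gamma_{t'}(y-x).
\end{equation}
Apply it in both directions with variance ratio $1+|h|/r$, and use \eqref{df} at $x$. If $x\in B_*$, $t(2r)\le t_*$ and $\fn(x,2r)\le1$, we get
\begin{equation}\label{lip}
|F(x+h,r)-F(x,r)|\le CN_0|h|/r+C\kappa\qquad(|h|\le r).
\end{equation}

\section{Quantitative uniqueness of tangent maps}\label{s3}

This section treats scales at which the frequency drops by much less than one. For $e^{10}t\le t_*$ put $w(x,t)=N(x,e^{10}t)-N(x,t)$. For $v\in\R^n$ let $\cN_v=(v\cdot y-\partial_v)\partial_v$. This is $|v|^2$ times the operator that counts the Hermite degree in the direction of $v$.

\begin{lemma}\label{tan}
There is a structural $w_0>0$ with the following property. Let $x\in S_*$ and $w(x,t)\le w_0$. Then there are an integer $d\ge2$ with $|N(x,t)-d|\le10^{-2}$ and a homogeneous harmonic polynomial $P$ of degree $d$ with $\|P\|=1$ such that
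\begin{equation}\label{uniq}
\|u_{x,t'}-P\|^2\le Cw(x,t)\qquad(t\le t'\le e^{10}t).
\end{equation}
If also $x'\in S_*$, $|x'-x|\le\sqrt t/2$ and $w:=w(x,t)+w(x',t)\le w_0$, then $v=A_x^{-1}(x'-x)/\sqrt t$ satisfies
\begin{equation}\label{dir}
\langle\min(1,\cN_v)P,P\rangle\le Cw .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dN}, $\int(W+\eta^2)\,dt'/t'\le2w(x,t)$ over $[t,e^{10}t]$. Since $\eta$ is increasing and doubling, $\eta^2\le Cw(x,t)$ on this interval. Choose a variance at which $W\le2w(x,t)$, and take $P=P_d/\|P_d\|$ there. By \eqref{ode}, $h/\|h\|$ moves by at most $C\sqrt{w(x,t)}$ over the interval. So \eqref{uniq} follows from Lemma \ref{harm}.

Let $d'$ be the degree at $x'$. Since $P^2$ is even, \eqref{uniq} shows that each half-space through the origin carries at least a third of $\|u_{x,t'}\|^2$. On $\{v\cdot y>0\}$ we have $\gamma(y-sv)\ge e^{-1/2}\gamma(y)$ for $0\le s\le1$. Hence $f(x',t')\ge f(x,t')-2$ on the whole interval. The same holds with $x$ and $x'$ exchanged. Comparing $t'=t$ with $t'=e^{10}t$ in \eqref{df} gives $10|d-d'|\le5$. Thus $d=d'$.

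Choose $t'\in[t,et]$ with $W(x,t')+W(x',t')\le2w$, and apply \eqref{res} at both points. In the coordinates of $u_{x,t'}$, the two Euler operators differ by $\sqrt{t/t'}\,\partial_v$. Let $\gamma'$ be the Gaussian of variance $(1+1/\Lambda)^{-1}$. Because $|A_x-A_{x'}|\le C\kappa/\Lambda^2$, both weights in \eqref{res} are at least $c\gamma'$ on $\{v\cdot y>0\}$. Subtracting gives
\[
\int_{v\cdot y>0}|\partial_vu_{x,t'}|^2\gamma'\le Cw .
\]
Dilate so that $\gamma'$ becomes $\gamma$. This multiplies $P$ by a factor comparable to one, since $d\le C\Lambda$.

Rotate so that $v=|v|e_1$, and write $g^+(y)=g(|y_1|,y')$. The last estimate says that the quadratic form of $\cN_v$ on the reflected solution is at most $Cw$. The operator $\min(1,\cN_v)$ is bounded, so \eqref{uniq} gives $\langle\min(1,\cN_v)P^+,P^+\rangle\le Cw$.

Expand $P=\sum_jH_j(y_1)Y_j(y')$ in the orthonormal Hermite polynomials $H_j$. The $Y_j$ have distinct Hermite degrees $d-j$, so they are orthogonal. If $j$ is even, $H_j^+=H_j$. If $j$ is odd, the Hermite equation gives
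\[
|\langle H_j^+,H_{j+1}\rangle|=\sqrt{2j/\pi}\,|H_{j-1}(0)H_{j+1}(0)|\ge c,
\]
because $H_{2i}(0)^2=4^{-i}\binom{2i}i$. In both cases $\langle\min(1,\cN_v)H_j^+,H_j^+\rangle\ge c\min(1,j|v|^2)$. Multiplying by $\|Y_j\|^2$ and summing proves \eqref{dir}.
\end{proof}

\begin{proposition}\label{simplex}
After decreasing $w_0$, the following holds. If $x_0,\dots,x_{n-1}\in S_*$, $|x_i-x_0|\le\sqrt t/2$ and $w=\sum_iw(x_i,t)\le w_0$, then
\[
|(x_1-x_0)\wedge\dots\wedge(x_{n-1}-x_0)|^2\le C\,t^{n-1}\,w/N(x_0,t).
\]
\end{proposition}

\begin{proof}
Let $P,d$ and $v_1,\dots,v_{n-1}$ come from Lemma \ref{tan} at $x_0$, and let $\mathsf v=|v_1\wedge\dots\wedge v_{n-1}|$. Identify $\mathcal H_d$ isometrically with the symmetric $d$-tensors. For a matrix $G$, write $\Gamma(G)=G^{\otimes d}$.

Put $G_i=I-v_i\otimes v_i$ and $G=G_{n-1}\cdots G_1$. The operator $\Gamma(G_i)$ multiplies the component of degree $j$ in the direction $v_i$ by $(1-|v_i|^2)^j$. So $1-\Gamma(G_i)^2$ and $(1-\Gamma(G_i))^2$ are both at most $2\min(1,\cN_{v_i})$. By \eqref{dir}, each partial product moves $P$ by at most $C\sqrt w$. Telescoping the squared norms then gives
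\[
1-\|\Gamma(G)P\|^2\le Cw .
\]

The same telescoping in $\R^n$ gives $|z|^2-|Gz|^2\ge c\sum_i(v_i\cdot z)^2$. Let $e$ be a unit vector orthogonal to all $v_i$. The last sum is at least $c\mathsf v^2|\pi_{e^\perp}z|^2$. Hence, with $\cN'=d-\cN_e$,
\[
\|\Gamma(G)P\|^2\le\langle(1-c\mathsf v^2)^{\cN'}P,P\rangle .
\]

Take $e=e_n$. Harmonicity gives
\[
d(d-1)-2d\langle\cN'P,P\rangle\le\|\partial_n^2P\|^2\le(n-1)\sum_{i<n}\|\partial_i^2P\|^2\le(n-1)d\langle\cN'P,P\rangle .
\]
Thus $\langle\cN'P,P\rangle\ge cd$, since $d\ge2$. By concavity of $j\mapsto1-(1-c\mathsf v^2)^j$ on $[0,d]$, we obtain $\min(1,d\mathsf v^2)\le Cw$. For small $w_0$ this is the claim.
\end{proof}

\section{Cone splitting}\label{s4}

We now allow the frequency to drop by an amount $K$ with $1\ll K\ll N_0$. No constant in this section depends on $N_0$.

\subsection{Propagation along a circle}
We say that $x$ is \emph{$K$-homogeneous on an interval $I\ni r$} if, for some $\nu\in[N_0/2,N_0]$,
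\[
|F(x,r')-F(x,r)-2\nu\log(r'/r)|\le K\qquad(r'\in I).
\]
Suppose that this holds on $[r/e,er]$ with $K\le N_0/10$. Comparing $\gamma_t$ with $\gamma_{et}$ and $\gamma_{t/e}$ gives
\begin{equation}\label{rad}
\PP_{x,r}\Bigl\{\bigl|\log\bigl(|y|/(r\sqrt{\nu/N_0})\bigr)\bigr|\ge\tfrac34\Bigr\}\le Ce^{-N_0/5}.
\end{equation}

\begin{lemma}\label{circle}
There is a structural $q$ with the following property. Let $0<\theta\le1/q$ and $q\log(1/\theta)\le K\le\theta^qN_0$. Let $x\in B_*$ and $t(r)\le t_*$, and let $x$ be $K$-homogeneous on $I=[e^{-7}r,e^7r]$. Let $L$ be a $k$-dimensional subspace such that
\[
\PP_{x,r'}\{|\pi_Ly|\ge\theta^7r\}\le\theta^{qK}\qquad(r'\in I).
\]
Then for every $y_0\in L^\perp$ with $|y_0|=r$, there is $r'\in[r/e,er]$ with $\PP_{x,r'}(B_{\theta r}(y_0))>\theta^{qK}$.
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$, and suppose that the conclusion fails. Put
\[
\mathfrak m=\int_0^\infty e^{F(0,r')-F(0,1)}(r')^{-2\nu}\,\PP_{0,r'}\,\frac{dr'}{r'}=\mathrm{const}\cdot u^2|y|^{-2\nu-n}\,dy .
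\]
For fixed $y$ this is a Gamma integral of large order. At least half of it comes from those $r'$ within a factor $e^{1/4}$ of $|y|\sqrt{N_0/\nu}$. With $Y_j=\{|\log|y||\le j\}$, the hypotheses and \eqref{rad} therefore give
\begin{equation}\label{masses}
\begin{gathered}
\mathfrak m(Y_5)\le Ce^K,\qquad\mathfrak m(Y_1)\ge ce^{-K},\\
\mathfrak m(B_\theta(y_0))+\mathfrak m(Y_5\cap\{|\pi_Ly|\ge\theta^7\})\le Ce^K\theta^{qK}.
\end{gathered}
\end{equation}

\emph{The weight.} Write $y=e^s(\sqrt{1-|z|^2}\,e^{i\varphi},z)\in L^\perp\times L$, with $y_0$ at $s=\varphi=0$, $z=0$. We work on the cylinder $\R\times\mathbb S^{n-1}$. Put
\begin{gather*}
\chi=\tfrac12s^2-15\log(2\cosh s-2\cos\varphi)+\theta^{-3}|z|^2,\\
\Omega=\{|s|\le3,\ |z|\le\theta^6\}\setminus B_\theta(y_0),\qquad\Omega'=\{|s|\le5,\ |z|\le\theta^5\}\setminus B_{\theta/2}(y_0).
\end{gather*}
On $\Omega'$ the derivatives of $\chi$ up to order four are bounded by $B=C\theta^{-4}$, and $\chi\le C\log(1/\theta)$. Moreover $\chi\ge-25$ for $|s|\le1$, and $\chi\le-29$ for $3\le|s|\le5$.

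The logarithm is harmonic in $(s,\varphi)$, and $|\chi_{ss}|\le C\theta^{-2}$. So at $z=0$, every unit vector $\xi$ tangent to the sphere satisfies
\[
\chi_{ss}+\nabla^2\chi(\xi,\xi)=\xi_\varphi^2+(\chi_{ss}+2\theta^{-3})|\xi_z|^2\ge1 .
\]
Hence the left side is at least $\frac12$ on $\Omega'$. With $g=\frac14-\chi_{ss}$, it follows that for all vectors $\xi$,
\begin{equation}\label{pc}
\nabla^2\chi(\xi,\xi)\ge(g+\tfrac18)|\xi|^2-CB^2\xi_s^2 .
\end{equation}

\emph{A Carleman estimate.} We use the usual commutator method \cite{Hor}. Let $\tau=\nu+k/2$ and $\psi=-\tau s+K\chi$. Note that $KB^2/\tau$ is as small as we wish when $q$ is large. Write
\[
e^\psi\bigl(\Delta-\tfrac{k^2}4\bigr)e^{-\psi}=\mathcal S_++\mathcal S_-,\qquad\mathcal S_+=\Delta+|\nabla\psi|^2-\tfrac{k^2}4,\qquad\mathcal S_-=-2\nabla\psi\cdot\nabla-\Delta\psi .
\]
For $v$ smooth and compactly supported in the interior of $\Omega'$,
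\[
2\int\mathcal S_+v\,\mathcal S_-v=K\int\Bigl(4\nabla^2\chi(\nabla v,\nabla v)+4\nabla^2\chi(\nabla\psi,\nabla\psi)v^2-v^2\Delta^2\chi\Bigr).
\]
Insert \eqref{pc}, and use the three relations
\begin{gather*}
\int g|\nabla v|^2=\int\Bigl(g\bigl(|\nabla\psi|^2-\tfrac{k^2}4\bigr)+\tfrac12\Delta g\Bigr)v^2-\int gv\,\mathcal S_+v,\\
g|\nabla\psi|^2+\nabla^2\chi(\nabla\psi,\nabla\psi)=\tfrac14\tau^2+O(\tau KB^2),\\
2\tau|v_s|\le|\mathcal S_-v|+CKB(|\nabla v|+|v|).
\end{gather*}
All errors are absorbed by $\int|\mathcal S_\pm v|^2$, $K\int|\nabla v|^2$ and $K\tau^2\int v^2$. We obtain
\begin{equation}\label{carl}
\tfrac12K\tau^2\int v^2\le\int|(\mathcal S_++\mathcal S_-)v|^2 .
\end{equation}

\emph{Conclusion.} Let $u_\sigma$ be a radial mollification of $u$ at scale $\sigma=1/\tau$. On balls of this size $e^\psi$ is comparable to a constant. Compare $u$ with its harmonic replacement on a ball $B_{2\sigma}$ centered in $Y_5$. The energy estimate and \eqref{small} bound the difference in $L^2$ by $C\kappa\tau^{-1}\|u\|_{L^2(B_{4\sigma})}$. Radial mollification fixes harmonic functions. So
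\[
\|u-u_\sigma\|_{L^2(B_\sigma)}+\tau^{-2}\|\Delta u_\sigma\|_{L^2(B_\sigma)}\le C\kappa\tau^{-1}\|u\|_{L^2(B_{4\sigma})},
\]
and trivially $\|\nabla u_\sigma\|_{L^2(B_\sigma)}\le C\tau\|u\|_{L^2(B_{2\sigma})}$.

Apply \eqref{carl} to $v=\zeta e^{\psi+ks/2}u_\sigma$. Here $\zeta$ is a cutoff equal to one on $\Omega$, with two derivatives bounded by $C\theta^{-12}$, whose gradient is supported at distance $c\theta^6\gg\sigma$ from $\Omega$ and from $\partial\Omega'$. After absorbing the terms containing $\kappa$, we get
\[
\int_\Omega e^{2K\chi}\,d\mathfrak m\le C\theta^{-24}\int_{\Omega'\setminus\Omega}e^{2K\chi}\,d\mathfrak m .
\]
By \eqref{masses} this implies $ce^{-51K}\le C\theta^{-24}(e^{-57K}+\theta^{(q-C)K})$. That is false for large $q$.
\end{proof}

\subsection{Flatness}
In this subsection $r=\ell/\eps$ and $K=\eps^2N_0$.

\begin{lemma}\label{long}
Let $\eps$ be small and $K\ge1$. If $x$ is $\eps^3$-pinched on $[\eps r,\eps^{-5}r]$, $x'\in B_*$ and $|x'-x|\le\eps^{1/2}r$, then $F(x',\cdot)\ge F(x,\cdot)-K$ on $[e^{-10}r,e^{10}r]$.
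\end{lemma}

\begin{proof}
Consider $F(x',r')-F(x,r')$ as a function of $\log r'$, for $r'\in[\eps r,\eps^{-4}r]$. By \eqref{dN}, \eqref{df} and \eqref{aff}, it is within $C(\eps^3N_0+\kappa)\log(1/\eps)$ of a convex function. By \eqref{lip}, its absolute value at $\eps^{-2}r$ and at $\eps^{-4}r$ is at most $C(\eps^{5/2}N_0+\kappa)$. A convex function lies above the extension of a chord. Since $\kappa\log(1/\eps)\le\kappa\log N_0\le Cc_0$, the claim follows.
\end{proof}

\begin{proposition}\label{apriori}
For each $\alpha>0$ there are $\delta,\cA>0$ with the following property. If $x_0,\dots,x_{n-1}\in S_*$ are $\delta$-pinched on $[\ell,\cA\ell]$ and $|x_i-x_0|\le\ell$, then
\[
|(x_1-x_0)\wedge\dots\wedge(x_{n-1}-x_0)|\le\alpha\ell^{n-1}.
\]
\end{proposition}

\begin{proof}
Let $\eps$ be small in terms of $\alpha$. If $N_0\le C\eps^{-2}$, apply Proposition \ref{simplex} with $t=4\ell^2$ and $\delta$ small. Otherwise $K$ is large, and we take $\delta\le\eps^3$ and $\cA\ge\eps^{-6}$.

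If the claim fails, the simplex contains an $(n-1)$-dimensional disc of radius $c\alpha\ell$. Let $z$ be its center and $e$ its unit normal. Lemma \ref{long}, used at each $x_i$, and the convexity in \eqref{Phi} give $|F(z',\cdot)-F(x_0,\cdot)|\le CK$ on $[e^{-10}r,e^{10}r]$ for all $z'$ in the simplex. So $z$ is $CK$-homogeneous there, and $\Phi_{z,r'}(h)\le CK$ for $h\perp e$ with $|h|\le c\alpha\ell$.

Take $\theta=1/q$. Chebyshev's inequality gives
\[
\PP_{z,r'}\{|\pi_{e^\perp}y|\ge\theta^7r\}\le C\exp(CK-c\alpha K/\eps).
\]
For small $\eps$ this contradicts Lemma \ref{circle}, applied with $L\subset e^\perp$ and $y_0\in e^\perp\cap L^\perp$.
\end{proof}

Fix $R\ge2$. For the rest of this section, constants may depend on $R$. The constant $\alpha_R>0$ is small and is fixed in the proof of Lemma \ref{cone}.

\begin{definition}
A finite set $\{h_i\}\subset B_{R\ell}$ \emph{surrounds at scale $\ell$} if both of the following hold.
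\begin{itemize}
\item There is a $k$-dimensional subspace $L_0$ such that $\max_ie\cdot h_i\ge\ell/R$ for every unit vector $e\in L_0$.
\item Every wedge product of $n-1$ of the $h_i$ has norm at most $\alpha_R\ell^{n-1}$.
\end{itemize}
A point $x$ is \emph{$(\ell,\eps)$-flat} if it is $\eps^2$-pinched on $I=[e^{-10}r,e^{10}r]$ and there is such a set with $F(x+h_i,\cdot)\le F(x,\cdot)+K$ on $I$ for all $i$.
\end{definition}

Let $\{h_i\}$ surround at scale $\ell$, and let $e_1,\dots,e_k$ be an orthonormal basis of $L_0$. The convex hull of the $h_i$ contains vectors $g_j^\pm$ with $\pi_{L_0}g_j^\pm=\pm e_j\ell/R$. Put $L=\operatorname{span}\{g_j^+\}$ and $g_j^0=g_j^++g_j^-$. The space $L$ is a graph of bounded slope over $L_0$, and $g_j^0\perp L_0$. Therefore
\begin{gather}
|g_j^0|\le C|\pi_{L^\perp}g_j^0|=C|\pi_{L^\perp}g_j^-|\le C\alpha_R\ell,\label{la1}\\
\ell\,|\pi_Ly|\le C\max_{j,\pm}(g_j^\pm\cdot y)_++C|y|\max_j|g_j^0|\qquad(y\in\R^n).\label{la2}
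\end{gather}
When $n=2$ we have $L=\{0\}$, and these statements are empty.

\begin{lemma}\label{cone}
There are $K_0,\eps_R$ with the following property. Let $\eps\le\eps_R$ and $K\ge K_0$, and let $x$ be $(\ell,\eps)$-flat. Then $|g_j^0|\le C\eps\ell$, and
\begin{equation}\label{conf}
\PP_{x,r'}\{|\pi_Ly|\ge\sigma r\}\le Ce^{-c\sigma K/\eps}\qquad(C\eps\le\sigma\le1,\ e^{-9}r\le r'\le e^9r).
\end{equation}
Suppose in addition that $x$ is $(K'/N_0)$-pinched on $I$, with $K_0\le K'\le K$. Then for every $h$, each of the intervals $[e^{-3}r,e^{-1}r]$ and $[er,e^3r]$ contains an $r'$ with
\begin{equation}\label{low}
\Phi_{x,r'}(h)\ge\bigl(c|\pi_{L^\perp}h|-C\eps|h|\bigr)N_0/r-CK' .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Phi} and convexity, $\Phi_{x,r'}\le CK$ on the convex hull of the $h_i$. For $g$ in this hull, Chebyshev's inequality gives $\PP_{x,r'}\{g\cdot y\ge\sigma\ell r\}\le\exp(CK-c\sigma K/\eps)$. Together with \eqref{rad} and \eqref{la2}, this yields
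\begin{equation}\label{rough}
\PP_{x,r'}\Bigl\{|\pi_Ly|\ge C\bigl(\sigma+\max_j|g_j^0|/\ell\bigr)r\Bigr\}\le Ce^{-c\sigma K/\eps}\qquad(C\eps\le\sigma\le1).
\end{equation}

Fix a small $\theta=\theta(R)$, and then take $\alpha_R$ and $\eps_R$ small. By \eqref{la1} and \eqref{rough}, Lemma \ref{circle} applies with parameter $CK$. Take $y_0$ in the direction of $\pi_{L^\perp}g_j^0$. By \eqref{la1}, $g_j^0\cdot y\ge c|g_j^0|r$ on $B_{\theta r}(y_0)$. Since $g_j^0/2$ lies in the hull,
\[
CK\ge\Phi_{x,r'}(g_j^0/2)\ge cN_0|g_j^0|/r-CK .
\]
Thus $|g_j^0|\le C\eps\ell$, and \eqref{rough} becomes \eqref{conf}.

For the last assertion, apply Lemma \ref{circle} with parameter $CK'$ at the radii $e^{\pm2}r$, with $y_0$ in the direction of $\pi_{L^\perp}h$. By \eqref{conf}, at least half of the resulting mass lies in $\{|\pi_Ly|\le C\eps r\}$, once $C$ is large. On this part of the ball, $h\cdot y\ge cr|\pi_{L^\perp}h|-C\eps r|h|$. This gives \eqref{low}.
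\end{proof}

\begin{proposition}\label{improve}
Let $\eps\le\eps_R$ and $K\ge K_0$. Let $x$ and $x'=x+h$ be $(\ell,\eps)$-flat, with $|h|\le R\ell$, and let $L$ be the subspace associated with $x$.
\begin{enumerate}
\item We have $|\pi_{L^\perp}h|\le C\eps\ell$.
\item Let $T$ be large in terms of $R$. Suppose that $K\ge T^3K_0$, that $|h|\le RT^{-3}\ell$, and that both points are $T^{-3}\eps^2$-pinched on $[e^{-10}T^{-2}r,e^{10}r]$. Then $|F(x',\cdot)-F(x,\cdot)|\le T^{-2}K$ on $[e^{-10}T^{-2}r,e^{10}T^{-2}r]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $K'=K$ in (1) and $K'=T^{-3}K$ in (2). In both cases $\eps|h|N_0/r+N_0|h|^2/r^2\le CK'$. By \eqref{aff}, the difference $D=F(x',\cdot)-F(x,\cdot)$ is within $CK'$ of an affine function of $\log r'$ on $I$.

Apply \eqref{low} at $x$ with $h$, and at $x'$ with $-h$. Each inequality holds at one radius on either side of $[r/e,er]$. Interpolating, we get
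\[
c|\pi_{L^\perp}h|N_0/r-CK'\le D\le CK'\qquad\text{on }[r/e,er].
\]
This proves (1), and it shows that $|D|\le CK'$ on this interval.

In case (2), $D$ is within $CK'\log T$ of an affine function on the longer interval. So $|D|\le CK'\log^2T\le T^{-2}K$ there.
\end{proof}

\subsection{Singular points away from a flat set}

\begin{proposition}\label{away}
Let $q_1=n+12$ and $\beta=1/(2q+16)$, and let $\eps$ be small in terms of $R$. Let $x,z\in S_*$, $r=|z-x|>0$ and $\ell=\eps r$. Let $\{h_i\}$ surround at scale $\ell$, with $x+h_i\in S_*$ and $|z-x-h_i|\ge r$. Suppose that $x$ and all $x+h_i$ are $\eps^{q_1}$-pinched on $[\eps r,\eps^{-5}r]$. Then $N_0>\eps^{-3/2}$. If moreover $N_0\ge\eps^{-5/2}$, then $\fn(z,\eps^\beta r)\le\eps^\beta$.
\end{proposition}

\begin{proof}
The distance condition gives $(z-x)\cdot g\le R^2\ell^2/2$ for all $g$ in the convex hull of the $h_i$. So by \eqref{la2},
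\begin{equation}\label{perp}
\max_j|g_j^0|\le C\eps\ell\quad\Longrightarrow\quad|\pi_L(z-x)|\le C\eps r .
\end{equation}

\emph{The case $N_0\ge\eps^{-5/2}$.} Here $K\ge\eps^{-1/2}$. By Lemma \ref{long}, used at the points $x+h_i$, the point $x$ is $(\ell,\eps)$-flat. So \eqref{conf} and the conclusion of \eqref{perp} hold. Lemma \ref{circle} applies with $\theta=\eps^{2\beta}$ and parameter $CK$. It gives $r'\in[r/e,er]$ with
\[
\PP_{x,r'}(B_{2\theta r}(z-x))\ge\theta^{CK}\ge e^{-\theta N_0}.
\]
Put $G=F(x,r')+N_0r^2/(r')^2$ and $r_1=\sqrt\theta\,r$. Comparing the two Gaussian weights on this ball gives $F(z,r_1)\ge G-C\theta N_0$. In the other direction, \eqref{ker} gives
\[
F(z,er_1)\le F(x,r')+\frac{N_0r^2}{(r')^2-e^2r_1^2}+C\log\frac1\theta\le G+C\theta N_0 .
\]
By \eqref{df} and monotonicity, $\fn(z,r_1)\le C\theta\le\eps^\beta$.

\emph{The case $N_0\le\eps^{-3/2}$ is impossible.} Now the frequency of each point changes by at most $w=\eps^{q_1-3/2}$ over the window. By Lemma \ref{tan}, the frequency at $x$ stays near an integer $d\ge2$ comparable to $N_0$. Apply that lemma with $t=r^2/2d$; note that $|h_i|\le C\eps\sqrt{dt}\le\sqrt t/2$. Write $\tilde g=A_x^{-1}g/\sqrt t$. Since $\cN_v\le d\min(1,\cN_v)$ on $\mathcal H_d$ for $|v|\le1$, \eqref{dir} gives $\|\partial_{\tilde g}P\|^2\le Cdw$ for all $g$ in the hull.

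Let $\tilde L=A_x^{-1}L$. Then $\|\nabla_{\tilde L}P\|\le C\sqrt w/\eps$. By the Gaussian Poincar\'e inequality, $P$ is within $C\sqrt w/\eps$ of its Gaussian average along $\tilde L$. That average lies in $\mathcal H_d(\tilde L^\perp)$, and its Laplacian has norm at most $Cd\sqrt w/\eps$. By \eqref{gap}, there is a homogeneous harmonic polynomial $Q$ of degree $d$ on the plane $\tilde L^\perp$, with $\|Q\|=1$, such that
\[
\|P-Q\|+\|u_{x,t}-Q\|\le Cd\sqrt w/\eps\le\eps^{q_1/2-7/2}.
\]
We have $\|\partial_vQ\|^2=\frac d2|\pi_{\tilde L^\perp}v|^2$. Hence $|\pi_{\tilde L^\perp}\tilde g_j^-|\le\eps^{q_1/2-4}$, and \eqref{la1} gives $|g_j^0|\le C\eps\ell$. By \eqref{perp} and $|A_x-I|\le C\kappa\Lambda^{-2}$, the point $\tilde z=A_x^{-1}(z-x)/\sqrt t$ satisfies $|\pi_{\tilde L}\tilde z|\le1$ and $\bigl||\tilde z|^2-2d\bigr|\le1$.

In a suitable complex coordinate $\zeta$ on $\tilde L^\perp$, we have $Q=(2^{d-1}d!)^{-1/2}\operatorname{Re}\zeta^d$. Stirling's formula and differentiation give
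\[
|\nabla Q(\tilde z)|^2\ge ce^{|\tilde z|^2/2},\qquad|\nabla^jQ(\tilde z)|^2\le(Cd)^{j-1}|\nabla Q(\tilde z)|^2\quad(j\ge1).
\]
Let $s\in\{s_0,es_0\}$, where $s_0=c/d$ and $c$ is small. As $Q$ is harmonic,
\[
\int Q^2\gamma_s(\cdot-\tilde z)=\sum_j\frac{s^j}{j!}|\nabla^jQ(\tilde z)|^2=Q(\tilde z)^2+s|\nabla Q(\tilde z)|^2(1+O(sd)).
\]
By \eqref{ker},
\[
\int(u_{x,t}-Q)^2\gamma_s(\cdot-\tilde z)\le Cd^{n/2}\eps^{q_1-7}|\nabla Q(\tilde z)|^2\le\eps s|\nabla Q(\tilde z)|^2 .
\]
Thus $f(z,es_0t)-f(z,s_0t)\le3/2$; changing the covariance from $a(x)$ to $I$ costs only $O(\kappa)$, as in Lemma \ref{int}. By \eqref{df}, $N(z,s_0t)<2$. This contradicts $z\in S_*$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

\subsection{A heat-flow inequality}
Let $\mu$ be a finite sum of point masses, and put $\Theta=\ell^2\gamma_{\ell^2}*\mu$. For $\xi\in\R^n$, let $X$ be a random point with law proportional to $\gamma_{\ell^2}(\xi-\cdot)\mu$. Let $Z$ and $\Sigma$ be the mean and covariance of $(X-\xi)/\ell$, and let $\sigma_1\ge\dots\ge\sigma_n$ be the eigenvalues of $\Sigma$. Define the excess, the defect and the energy by
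\[
\mathsf e=\sigma_{n-1}+\sigma_n,\qquad\mathsf d=\sum_{i\le k}(1-\sigma_i)^2+\Sigma Z\cdot Z,\qquad\mathcal M=\ell^{-2}\int\bigl(\tfrac12\Theta^2+\ell^2|\nabla\Theta|^2\bigr)\,d\xi .
\]

\begin{lemma}\label{heat}
We have $\ell\,\partial_\ell\mathcal M\le\ell^{-2}\int\Theta^2(3\mathsf e-\mathsf d)\,d\xi$.
\end{lemma}

\begin{proof}
By scaling we may compute at $\ell=1$. Then $\nabla\Theta=\Theta Z$ and $\nabla Z=\Sigma-I$. Put $\mathsf t=n-\operatorname{tr}\Sigma$. The heat equation gives
\[
\tfrac12\partial_\ell\mathcal M=\int\bigl(\tfrac12\Theta^2+\tfrac32|\nabla\Theta|^2-(\Delta\Theta)^2\bigr).
\]
Use $\int(\Delta\Theta)^2=\int|\nabla^2\Theta|^2$ and $\int\dv(\Theta^2|Z|^2Z)=0$ to eliminate the terms $|Z|^4$ and $\mathsf t|Z|^2$. This yields
\[
\int(\Delta\Theta)^2=\int\Theta^2\bigl(\tfrac34|I-\Sigma|^2+\tfrac14\mathsf t^2+\tfrac12(\Sigma-I)Z\cdot Z\bigr).
\]
Also $\int\Theta^2\mathsf t=2\int\Theta^2|Z|^2$. Therefore
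\[
\tfrac12\partial_\ell\mathcal M=\int\Theta^2\bigl(\tfrac32-\tfrac34|I-\Sigma|^2-\tfrac14(\mathsf t-2)^2-\tfrac12\Sigma Z\cdot Z\bigr).
\]
Finally, $|I-\Sigma|^2\ge\sum_{i\le k}(1-\sigma_i)^2+2-2\mathsf e$.
\end{proof}

\subsection{An extremal configuration}
The following structural constants are chosen in this order:
\[
c_*,\quad R,\quad T,\quad\eps_0,\quad(\delta_0,\cA),\quad c_0,\quad m,\quad Q_0 .
\]
Put $\ell_*=\sqrt{t_*}/\cA$. Let $0<r_0\le\ell_*$, and let $E\subset S_*$ be a finite $r_0$-separated set. Define
\[
Q=\sup\ \#E'\,(r_0/\ell)^k\,N_0^{-m}.
\]
The supremum is over $r_0\le\ell\le\ell_*$, $2\le N_0\le C_0\Lambda$, and $E'\subset E$ such that $\diam E'\le\ell/2$ and $N(x,\cA^2\ell^2/2N_0)\le N_0$ on $E'$.

\begin{proposition}\label{Q}
We have $Q\le Q_0$.
\end{proposition}

Suppose that $Q>Q_0$. Choose $(\ell,N_0,E')$ attaining at least $Q/2$, and take this $\ell$ as the unit of length. Let $\mu$ be the uniform probability measure on $E'$. Then $\fn(x,\cA)\le1$ on $E'$, and each atom has mass at most $2r_0^kN_0^{-m}/Q$. For $r_0\le\ell\le1$ and $0<\theta,\zeta\le1$, we claim that
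\begin{equation}\label{ext}
\mu(B_\ell(x))\le C\ell^k,\qquad\mu\{z\in B_\ell(x):\fn(z,\theta\ell)\le\zeta\}\le C\cA^2\theta^{-2}\zeta^{m-1}\ell^k .
\end{equation}

The first bound follows directly from the definition of $Q$, and it is trivial for $\ell>1$. For the second, we may assume $\zeta N_0\ge2$, since otherwise the set is empty. Put $\ell_1=\theta\ell\sqrt\zeta/\cA$. If $\ell_1\ge r_0$, split the set into $C(\ell/\ell_1)^n$ pieces of diameter at most $\ell_1/2$. By the definition of $Q$ at level $\zeta N_0$, each piece has mass at most $2\zeta^m\ell_1^k$. If $\ell_1<r_0$, the set has at most $C(\ell/r_0)^n$ atoms, each of mass at most $\zeta^mr_0^k$. Both cases give \eqref{ext}.

Now let $\ell$ decrease from $1$. We remove points from $E'$, one at a time, as soon as one of the following holds:
\begin{itemize}
\item[(i)] $\ell^{-k}\int e^{-|y-x|^2/8\ell^2}\,d\mu(y)\le c_*$, the integral being over the points still present;
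\item[(ii)] $\fn(x,\ell)\le1-\delta_0$.
\end{itemize}
Let $\ell_x$ be the scale at which $x$ is removed. Put $E_\ell=\{x:\ell_x<\ell\}$ and $\mu_\ell=\mu|_{E_\ell}$, and let $E^{\rm ii}$ be the set of points removed by (ii). Each $x\in E_\ell$ is $\delta_0$-pinched on $[\ell,\cA]$. If $Q_0$ is large, rule (i) makes $E_{r_0}$ empty. We measure sets of pairs $(x,\ell)$, with $x\in E_\ell$ and $\ell\le1$, by $d\mu_\ell(x)\,d\ell/\ell$.

Apply Lemma \ref{heat} to $\mu_\ell$ between removals. We can write $\mathcal M=\ell^{-k}\iint\phi((x-y)/\ell)\,d\mu_\ell\,d\mu_\ell$ with $|\phi(h)|\le Ce^{-|h|^2/8}$. So a removal changes $\mathcal M$ by at most $Cc_*$ times the removed mass in case (i), and by at most $C$ times that mass in case (ii). The initial value of $\mathcal M$ is at least a dimensional constant, and the final value is zero. Fixing a small dimensional $c_*$, we obtain
\begin{equation}\label{balance}
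c+\mathrm{Def}\le3\,\mathrm{Exc}+C\mu(E^{\rm ii}).
\end{equation}
Here $\mathrm{Def}$ and $\mathrm{Exc}$ are the integrals of $\Theta^2\mathsf d$ and $\Theta^2\mathsf e$ against $\ell^{-3}d\xi\,d\ell$.

Let $x\in E_\ell$. Since (i) fails at $x$, \eqref{ext} gives a structural $R$ with
\begin{equation}\label{dens}
\mu_\ell(B_{R\ell}(x))\ge\ell^k/R .
\end{equation}
Hence, for $\xi\in B_\ell(x)$, we have $\Theta\ge c$, and all moments of $(X-x)/\ell$ are bounded. In particular $\mathsf d$ is $C/\ell$-Lipschitz on this ball.

Call $(x,\ell)$ \emph{balanced} if there is a $k$-dimensional subspace $L_0$ such that
\[
\mu_\ell\{x+h:|h|<R\ell,\ e\cdot h\ge\ell/R\}\ge\ell^k/R\qquad\text{for every unit }e\in L_0 .
\]
Suppose that $\mathsf d(x)$ is below a small structural threshold, and let $L_0$ be spanned by the first $k$ eigenvectors of $\Sigma$ at $\xi=x$. For unit $e\in L_0$, the variable $e\cdot(X-x)/\ell$ has variance near one, mean near zero and bounded fourth moment. So it exceeds $c$ with probability at least $c$. Thus $(x,\ell)$ is balanced, after enlarging $R$ once.

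Consequently $\int_{B_\ell(x)}\Theta^2\mathsf d\ge c\ell^n$ for every unbalanced pair. Let $\cU<\infty$ be the measure of the set of unbalanced pairs. By Fubini's theorem and \eqref{ext}, $\cU\le C\,\mathrm{Def}$. So \eqref{balance} gives
\begin{equation}\label{contra}
1+\cU\le C_2\bigl(\mathrm{Exc}+\mu(E^{\rm ii})\bigr),
\end{equation}
where $C_2$ is independent of $T$ and of the later constants. The next two lemmas contradict \eqref{contra}, and so prove Proposition \ref{Q}.

\begin{lemma}\label{exc}
The constants $T,\eps_0,\delta_0,\cA$ can be chosen so that $\mathrm{Exc}\le(1+\cU)/4C_2$.
\end{lemma}

\begin{proof}
For $x_0,\dots,x_{n-1}\in E_\ell$ with diameter at most $\ell$, put $\mathsf v=\ell^{1-n}|\bigwedge_{i\ge1}(x_i-x_0)|$. Given a small $\eps_0\le\eps_R$, take $\delta_0\le\eps_0^3$ so small and $\cA\ge\eps_0^{-6}$ so large that Proposition \ref{apriori} gives two facts. First, $\mathsf v\le\eps_0$ always. Second, the wedge condition in the definition of surrounding holds for the vectors from any $x\in E_\ell$ to the points of $E_\ell\cap B_{R\ell}(x)$.

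\emph{Step 1: most pairs are flat.} Let $\eps_j=T^{-j}\eps_0$, for those $j\ge0$ with $\eps_j^2N_0\ge TK_0$. Let $\mathcal B_j$ be the measure of the set of pairs $(x,\ell)$ such that $x$ is not $(\ell,\eps_j)$-flat. By Lemma \ref{long}, every balanced pair is $(\ell,\eps_0)$-flat. So $\mathcal B_0\le\cU$.

Let $j\ge1$ and $T^3\ell\le1$. Call $x'\in E_\ell$ good if it is $(T^3\ell,\eps_{j-1})$-flat and $(\eps_j^2/T)$-pinched on $[e^{-10}\ell/\eps_j,\ e^{10}T^2\ell/\eps_j]$. Let $\mathcal P_j$ be the measure of the set of pairs for which this pinching fails.

Suppose that $(x,\ell)$ is balanced, that $x$ is good, and that the bad points of $B_{R\ell}(x)$ have mass less than $\ell^k/R$. Then the vectors from $x$ to the good points of that ball surround at scale $\ell$. By Proposition \ref{improve}(2), $x$ is $(\ell,\eps_j)$-flat. Using Fubini's theorem, \eqref{ext} and $\mu_\ell\le\mu_{T^3\ell}$, we conclude that
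\[
\mathcal B_j\le\cU+C_3(\mathcal B_{j-1}+\log T+\mathcal P_j),
\]
with $C_3$ independent of $T$. Fix $T$ so that Proposition \ref{improve} applies and $T^2\ge2C_3$. From now on $C$ may depend on $T$, but not on later constants.

Let $o_x(r)$ be the increase of $\fn(x,\cdot)$ over $[e^{-10}r,e^{10}T^2r]\cap[\ell_x,\cA]$. Then $\int o_x\,dr/r\le C\delta_0$. Also, the sum of $\eps_j^2$ over those $j$ with $\eps_j^2/T<o_x(r)$ is at most $Co_x(r)$. Substitute $r=\ell/\eps_j$ in each $\mathcal P_j$, and count separately the windows that pass $\cA$. This gives
\[
\sum_j\eps_j^2\mathcal P_j\le C\delta_0+\sum_j\eps_j^2\log_+\frac C{\cA\eps_j}\le C(\delta_0+\cA^{-2}).
\]
Multiplying the recursion by $\eps_j^2$, summing and absorbing, we get
\begin{equation}\label{Bj}
\sum_j\eps_j^2\mathcal B_j\le C\eps_0^2(1+\cU).
\end{equation}

\emph{Step 2: simplices are thin.} Put $\hat w(x,\ell)=\min(1,w(x,4\ell^2))$ if $e^5\sqrt{8N_0}\,\ell\le\cA$, and $\hat w=1$ otherwise. The integral of $\hat w/N_0$ over all pairs is at most $C(\delta_0+\cA^{-2})$. We claim that
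\[
\mathsf v^2\le C\sum_i\Bigl(\frac{\hat w(x_i,\ell)}{N_0}+\sum_j\eps_j^2\,\mathbf 1\{x_i\text{ is not }(\ell,\eps_j)\text{-flat}\}\Bigr).
\]

Suppose first that flatness fails for some vertex, and let $j$ be the first level at which it does. Then $\mathsf v\le C\eps_j$. This follows from $\mathsf v\le\eps_0$ if $j=0$, and from Proposition \ref{improve}(1) at level $j-1$ otherwise.

If flatness never fails, then $\mathsf v^2\le C/N_0$. This follows from Proposition \ref{improve}(1) at the last level, or from $\mathsf v\le\eps_0$ if there are no levels. That bound suffices when $\sum_i\hat w(x_i,\ell)>w_0$. In the remaining case Proposition \ref{simplex} gives the claim.

Integrating the claim and using \eqref{ext} and \eqref{Bj}, we find
\[
\mathcal V:=\int_0^1\int_{\diam\le\ell}\mathsf v^2\,\ell^{-k(n-1)}\,d\mu_\ell^{\otimes n}\,\frac{d\ell}\ell\le C\eps_0^2(1+\cU).
\]

\emph{Step 3: the excess.} For $x\in E_\ell$, let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of
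\[
\ell^{-n}\int e^{-|h|^2/4\ell^2}\,h\otimes h\,d\mu_\ell(x+h),
\]
and let $\pi_x$ be the projection onto the last two eigenvectors. The quantity $\ell^2\mathsf e$ is the least mean square distance from $X$ to an affine $k$-plane. So $\ell^2\mathsf e\le\mathbb E|\pi_X(X'-X)|^2$, where $X'$ is an independent copy of $X$. Integrating in $\xi$ gives
\[
\ell^{-2}\int\Theta^2\mathsf e\,d\xi\le C\int\lambda_{n-1}\,d\mu_\ell(x).
\]

By the Cauchy--Binet formula, $\lambda_1\cdots\lambda_{n-1}$ is at most
\[
D(x,\ell)=\int\ell^{2-2n}|h_1\wedge\dots\wedge h_{n-1}|^2\prod_i\ell^{-k}e^{-|h_i|^2/4\ell^2}\,d\mu_\ell(x+h_i).
\]
Split this integral according to the least $i\ge0$ for which the simplex has diameter at most $2^i\ell$. Only $2^i\ell\le1$ occurs, since $\diam E'\le\frac12$. Use the Gaussian decay and $\mu_\ell\le\mu_{2^i\ell}$. We find that $D\le C\eps_0^2$, and that the integral of $D$ over all pairs is at most $C\mathcal V$.

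For a balanced pair $\lambda_1\cdots\lambda_k\ge c$, so $\lambda_{n-1}\le CD$. For any pair $\lambda_{n-1}\le D^{1/(n-1)}$. Thus $\mathrm{Exc}\le C\mathcal V+C\eps_0^{2/(n-1)}\cU$. Taking $\eps_0$ small finishes the proof.
\end{proof}

\begin{lemma}\label{lost}
If $c_0$ is small and $m$ is large, then $\mu(E^{\rm ii})\le(1+\cU)/4C_2$.
\end{lemma}

\begin{proof}
Here $C$ may depend on all constants chosen before $m$. By \eqref{ext}, the points removed by (ii) at $\ell=1$ have mass at most $C(1-\delta_0)^{m-1}$. For a dyadic cube $\mathcal Q$ of side $\ell\le1$, let $E_{\mathcal Q}$ be the set of $z\in E^{\rm ii}\cap\mathcal Q$ with $\ell/2\le\ell_z<\ell$. By \eqref{ext},
\begin{equation}\label{EQ}
\mu(E_{\mathcal Q})\le C(1-\delta_0)^{m-1}\ell^k .
\end{equation}

Let $\vartheta=2^{-j}$ with $j\ge j_0$, where $j_0$ is large and independent of $m$. Put $\hat\vartheta=\vartheta$ if $N_0\ge\vartheta^{-3}$, and $\hat\vartheta=\vartheta^3$ otherwise. Call $x\in E_{\ell'}$ good if $(x,\ell')$ is balanced and $x$ is $\vartheta^{4q_1}$-pinched on $[\ell',\vartheta^{-24}\ell']$. Call $\mathcal Q$ \emph{$j$-regular} if, for some $\ell'\in[\hat\vartheta\ell/2,\hat\vartheta\ell]$, both of the following hold in the concentric ball of radius $(2R+n)\ell$:
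\begin{itemize}
\item the set $E_\ell\setminus E_{\ell'}$ has mass less than $\ell^k/2R$;
\item the bad points of $E_{\ell'}$ have mass less than $(\ell')^k/2R$.
\end{itemize}

If $\mathcal Q$ is not $j$-regular, then either the first condition fails for $\ell'=\hat\vartheta\ell/2$, or the second fails for all $\ell'$. Each removed point is counted for at most $Cj$ cubes. The bad pairs have measure at most $\cU+Cj\vartheta^{-4q_1}$. Hence
\begin{equation}\label{carleson}
\sum_{\mathcal Q\text{ not $j$-regular}}\ell(\mathcal Q)^k\le C2^{Cj}(1+\cU).
\end{equation}

We claim that if $\mathcal Q$ is $j$-regular and $z\in E_{\mathcal Q}$, then
\begin{equation}\label{claim}
N_0\ge\vartheta^{-3}\qquad\text{and}\qquad\fn(z,\vartheta\ell)\le\vartheta^{\beta/2}.
\end{equation}
By \eqref{dens} at $(z,\ell)$ and regularity, $B_{R\ell}(z)$ contains a good point of $E_{\ell'}$. Let $x$ be a good point nearest to $z$, and put $r=|x-z|<R\ell$. Since $(x,\ell')$ is balanced and the bad points have small mass, the vectors from $x$ to the good points of $B_{R\ell'}(x)$ surround at scale $\ell'$. None of those points is closer to $z$ than $x$ is.

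Next we bound $r$ from below. If $m$ is large, \eqref{dens} and \eqref{ext} give $x'\in B_{R\ell'}(x)$ with $\fn(x',R\ell')>1-\delta_0/2$. On the other hand, $\fn(z,\ell/2)\le1-\delta_0$. By \eqref{df}, the increments of $F(x',\cdot)$ and $F(z,\cdot)$ over $[\ell/4,\ell/2]$ differ by at least $\delta_0N_0\log2-O(\kappa)$. If $c_0$ is small in terms of $\delta_0$, then \eqref{lip} forces $|x'-z|\ge\ell/C$. Since $j_0$ is large, $r\ge\ell/C$.

Thus $\eps=\ell'/r$ lies in $[\hat\vartheta/C,C\hat\vartheta]$, and Proposition \ref{away} applies. If $N_0<\vartheta^{-3}$, then $\hat\vartheta=\vartheta^3$ and $N_0\le\eps^{-3/2}$, which that proposition excludes. So $N_0\ge\vartheta^{-3}\ge\eps^{-5/2}$, and $\fn(z,\eps^\beta r)\le\eps^\beta$. This proves \eqref{claim}.

Suppose that $E_{\mathcal Q}\ne\varnothing$. By \eqref{claim}, there is a first $j\ge j_0$ for which $\mathcal Q$ is not $j$-regular. If $j=j_0$, we use \eqref{EQ}. If $j>j_0$, then \eqref{claim} for $j-1$ and \eqref{ext} give
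\[
\mu(E_{\mathcal Q})\le C4^j2^{-(j-1)(m-1)\beta/2}\ell^k .
\]
Summing with \eqref{carleson}, we obtain
\[
\mu(E^{\rm ii})\le C(1+\cU)\Bigl((1-\delta_0)^{m-1}+\sum_{j>j_0}2^{Cj-(j-1)(m-1)\beta/2}\Bigr).
\]
The last factor tends to zero as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use Proposition \ref{Q} with $\ell=\ell_*$ and $N_0=C_0\Lambda$, for which the frequency condition holds automatically. It shows that an $r_0$-separated subset of $S(u)\cap B_{\ell_*/4}$ has at most $C\Lambda^m(\ell_*/r_0)^k$ points.

Return to the original coordinates and cover $B_1$ by $C\ell_*^{-n}$ balls of radius $c\ell_*$. For $r\le c\ell_*$, a maximal $r$-separated subset of $S(u)$ then has at most $C\Lambda^m\ell_*^{-2}r^{2-n}$ points. The balls of radius $2r$ about these points cover the $r$-neighborhood of $S(u)$. Its volume is therefore at most $C\Lambda^m\ell_*^{-2}r^2$. For $r>c\ell_*$ this bound is trivial. Since $\ell_*=c\rho\Lambda^{-q_0-1}$ and $\Lambda=C(1+\cD)$, the theorem follows.
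\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
Condition \eqref{rho} holds with $\rho=c(1+\cD)^{-C}(1+M)^{-p/(2p-n)}$, where $c,C$ also depend on $\alpha$ and $C'$.
\end{proof}

\section{Sharpness and boundary estimates}

The example uses the classical mechanism behind the square Dini condition for quasiconformal maps; compare \cite{Car}. Jiang and Wang \cite[Appendix A]{JW} use quasiconformal geometry to obtain continuous coefficients and a nodal line of infinite length. Here we keep track of the modulus.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\eps$ be small. For $y=\operatorname{Im}\zeta>0$ put
\[
g(\zeta)=\eps\sum_{j\ge10}\omega(2^{-j})e^{i2^j\zeta}.
\]
The condition $\omega(t)\le C\omega(t^2)$ gives $\omega(2^{-j})\le C(i/j)^C\omega(2^{-i})$ for $j\le i$. Hence $y|g'|+y^2|g''|\le C\eps\,\omega(\min(y,1))$.

Let $\Psi'=e^g$, with $\Psi(\zeta)-\zeta\to0$ as $y\to\infty$. Then $\Psi-\mathrm{id}$ is periodic and $O(\eps)$. We use the following criterion \cite{Ahl,BP}. If $\sup2y|\Psi''/\Psi'|=k_0<1$, then $\Psi$ is univalent, and the formula $\Psi(\bar\zeta)=\Psi(\zeta)+(\bar\zeta-\zeta)\Psi'(\zeta)$ extends it to a quasiconformal homeomorphism of $\mathbb C$ with $|\Psi_{\bar\zeta}|\le k_0|\Psi_\zeta|$. Here $k_0\le C\eps$.

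Define $a_2$ by $a_2\circ\Psi=D\Psi\,D\Psi^{\mathsf T}/\det D\Psi$. Then $v=\operatorname{Im}\Psi^{-1}$ solves $\dv(a_2\nabla v)=0$. The matrix $a_2\circ\Psi$ is a smooth function of $\Psi_{\bar\zeta}/\overline{\Psi_\zeta}$. This quotient vanishes in the upper half-plane. In the lower half-plane it equals $(\zeta-\bar\zeta)g'(\bar\zeta)e^{2i\operatorname{Im}g(\bar\zeta)}$. It is therefore $O(\eps\omega(|y|))$, and its gradient is $O(\eps\omega(|y|)/|y|)$. So its modulus of continuity is at most $C\eps\omega$. The map $\Psi^{-1}$ is locally $\frac12$-H\"older, and $\omega(\sqrt t)\le C\omega(t)$. Thus $a_2$ has modulus $\omega$ when $\eps$ is small.

Let $J=[0,2^{-9}\pi]$, which is one period. Then $\Psi(J)\subset B_{1/2}\cap\{v=0\}$. Suppose that $\Psi(J)$ had finite length. The Poisson representation of $\Psi-\mathrm{id}$ would then bound $\int_J|e^{g(x+iy)}|\,dx$ uniformly in $y$. Since $\operatorname{Re}g$ has mean zero, it would be bounded in $L^1(J)$. The $L^1$ and $L^2$ norms of a lacunary series are comparable \cite[Chapter V]{Zyg}. We would get $\sum_j\omega(2^{-j})^2<\infty$, contrary to the hypothesis. So $\mathcal H^1(\Psi(J))=\infty$.

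Put $u=v(x_1,x_2)\,x_3$ and $a=a_2\oplus I_{n-2}$. Then $\dv(a\nabla u)=0$. By quasisymmetry, $\sup|v|$ is doubling on discs. Hence $\sup|u|$ is doubling on balls, and local boundedness gives \eqref{doub}. At each point of $\Psi(J)\times\{0\}\times\R^{n-3}$ the vanishing order of $u$ is at least $3/2$, and so at least $2$. Therefore $\mathcal H^{n-2}(S(u))=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bdry}]
We use the reduction in \cite[Section 6]{WZ}. Near $x_0$, flattening, odd reflection and a dilation turn $u$ into a solution of \eqref{eq} in $B_2$ with $b=0$. The change of variables is $C^1$ and bi-Lipschitz, and it carries $S_\Omega(u)$ into the singular set of the new solution. The new leading coefficients have modulus $Ct^\alpha$, the new potential has $L^p$ norm at most $CM$, and \eqref{doub} holds with $\cD\le C(1+M^{2p/(3p-2n)})$. All these constants depend only on $n,p,\Omega$. Apply Corollary \ref{holder} and change variables back.
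\end{proof}

\begin{thebibliography}{99}
\bibitem{Ahl} L. V. Ahlfors, \emph{Sufficient conditions for quasiconformal extension}, Ann. of Math. Studies 79 (1974), 23--29.
\bibitem{BP} J. Becker and Ch. Pommerenke, \emph{Schlichtheitskriterien und Jordangebiete}, J. Reine Angew. Math. 354 (1984), 74--94.
\bibitem{Car} L. Carleson, \emph{On mappings, conformal at the boundary}, J. Analyse Math. 19 (1967), 1--13.
\bibitem{CNV} J. Cheeger, A. Naber and D. Valtorta, \emph{Critical sets of elliptic equations}, Comm. Pure Appl. Math. 68 (2015), 173--209.
\bibitem{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.
\bibitem{FGJW} B. Foster, J. Greilhuber, X. Jiang and Z. Wang, \emph{Sharp upper bounds for critical sets of harmonic functions}, arXiv:2612.11442.
\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Unique continuation for elliptic operators: a geometric-variational approach}, Comm. Pure Appl. Math. 40 (1987), 347--366.
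\bibitem{HHL} Q. Han, R. Hardt and F.-H. Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. 51 (1998), 1425--1443.
\bibitem{Hor} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.
\bibitem{HJ} Y. Huang and W. Jiang, \emph{Volume estimates for singular sets and critical sets of elliptic equations with H\"older coefficients}, arXiv:2309.08089.
\bibitem{JW} W. Jiang and J. Wang, \emph{Geometric sets of elliptic equations with Dini coefficients}, arXiv:2609.17224.
\bibitem{Lin} F.-H. Lin, \emph{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. 44 (1991), 287--308.
\bibitem{Log} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018), 221--239.
\bibitem{NV} A. Naber and D. Valtorta, \emph{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math. 70 (2017), 1835--1897.
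\bibitem{NV2} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017), 131--227.
\bibitem{OAI} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, September 2026, github.com/openai/math.
\bibitem{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996), 521--539.
\bibitem{ST} G. Savar\'e and G. Toscani, \emph{The concavity of R\'enyi entropy power}, IEEE Trans. Inform. Theory 60 (2014), 2687--2693.
\bibitem{SZ} Z. Shen and J. Zhuge, \emph{A near-quadratic bound for critical sets of harmonic functions}, arXiv:2611.29500.
\bibitem{WZ} Z. Wang and J. Zhu, \emph{Bounds of singular sets for elliptic equations in $C^{1,Dini}$ domains with singular potentials}, arXiv:2609.21988.
\bibitem{Zyg} A. Zygmund, \emph{Trigonometric Series}, Vol. I, 2nd ed., Cambridge University Press, 1959.
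\end{thebibliography}

\end{document}
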